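# Nondegeneracy of Hagen–Poiseuille flow at every Reynolds number, with applications to Leray's problem and wall laws in rough pipes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the steady Navier–Stokes operator, linearized at Hagen–Poiseuille flow in an infinite three-dimensional pipe, is invertible for every flux, with no symmetry or periodicity assumption. The bound on the inverse has the sharp order in the Reynolds number. The proof rests on an exact sum-of-squares identity from which the Reynolds number cancels. We deduce, for every flux, local uniqueness of Hagen–Poiseuille flow, solvability of Leray's problem in slightly perturbed pipes, and the Dirichlet and Navier wall laws in rough pipes. For random roughness with a finite range of dependence, the Navier law holds at rate $\varepsilon^{3/2}$ with Gaussian tails. This answers a question of Higaki, Lu and Zhuge.

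## 1. Introduction

Write $x=(x',z)\in\mathbb R^2\times\mathbb R$, with cylindrical coordinates $(r,\theta,z)$. Let $B$ be the unit disc, $D=B\times\mathbb R$ and $\Gamma=\partial D$. In a pipe $\Omega$ we consider

$$-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad \int u_3\,dx'=\Phi .\tag{NS}$$

Put
$$U=(1-r^2)_+,\qquad \mathbf U=Ue_z,\qquad R=2\Phi/\pi,\qquad \kappa=1+|R|.$$
The Hagen–Poiseuille flow $R\mathbf U$ solves (NS) in $D$, and $R$ is its Reynolds number. A perturbation theory around this flow requires its linearization to be invertible. The energy method gives this only for small flux.

### Previous results

*Leray's problem* asks for a solution in a distorted pipe that tends to Poiseuille flow in the outlets. Amick [Am] solved it for small flux. Ladyzhenskaya and Solonnikov [LS] constructed solutions for every flux, but identified their limits only for small flux.

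*Invertibility for every flux* was proved by Wang and Xie [WX] in the axisymmetric class. In that class, Sha, Wang and Xie [SWX] recently proved global rigidity of bounded flows without reversal. For two-dimensional channels, invertibility for every flux is due to Galdi, Gazzola, Korobkov, Ren and Sperone [GGKRS], building on McLeod [HM].

*Without symmetry*, Chen, Wei and Zhang [CWZ] proved spectral stability in a pipe of period $L$ when $R\ge C(1+L)$. This leaves out intermediate Reynolds numbers and, at each fixed $R$, the long waves of the infinite pipe. Åsén and Kreiss [AK] bounded the resolvent in certain parameter ranges.

*Wall laws.* For random two-dimensional channels with a finite range of dependence, Gérard-Varet [GV] proved the Navier law at rate $\varepsilon^{3/2}|\log\varepsilon|^{1/2}$ in mean square. Higaki, Lu and Zhuge [HLZ] obtained the rate $\varepsilon^{3/2}$ in three-dimensional pipes, with exponential or Gaussian tails under a spectral gap or log-Sobolev inequality. They ask whether the stochastic integrability can also be improved under a finite range of dependence. Both works require small flux.

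### Notation

For a set $A\subset\mathbb R^3$ and $j\in\mathbb Z$, let $A_j=A\cap\{j<z<j+1\}$. We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_j$ for the $L^2$ norm on the $j$-th slab, and $\|\cdot\|_{\rm ul}=\sup_j\|\cdot\|_j$.

A field $w$ is *solenoidal in $\Omega$* if $\operatorname{div}w=0$ and $\chi(z)w\in H^1_0(\Omega)^3$ for all $\chi\in C_c^\infty(\mathbb R)$. Such fields are extended by zero. Let $\mathcal V_{\rm ul}(\Omega)$ consist of those with zero flux and $\|\nabla w\|_{\rm ul}<\infty$.

Let $\mathcal V(\omega)$ be the space of divergence-free fields in $H^1_0(\omega)^3$, with norm $\|\nabla w\|$. Its elements have zero flux. *Test fields* are elements of $\mathcal V(\Omega)$ with bounded support. A solution of (NS) is a solenoidal field of flux $\Phi$ with $\int(\nabla u-u\otimes u):\nabla\psi=0$ for all test fields $\psi$.

The linearization at $R\mathbf U$ is
$$\langle\mathcal L_Rv,\psi\rangle=\int\nabla v:\nabla\psi+R\,\mathcal B(v,\psi),\qquad \mathcal B(v,\psi)=-\int(\mathbf U\otimes v+v\otimes\mathbf U):\nabla\psi .$$

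### New results

**Theorem 1 (nondegeneracy).** *For every $R\in\mathbb R$, the operator $\mathcal L_R:\mathcal V(D)\to\mathcal V(D)'$ is an isomorphism. With an absolute constant $c>0$,*
$$c(1+|R|)\le\|\mathcal L_R^{-1}\|\le 1+\tfrac32|R|.$$

In the units of stability theory the operator is $R^{-1}\mathcal L_R$. Its resolvent at the origin is therefore $O(R^2)$, the growth found numerically in [MT].

**Theorem 2 (local uniqueness and decay).** *There is an absolute constant $c_0>0$ such that, for every $\Phi$:*

*(a) A solution of (NS) in $D$ with $\|\nabla(u-R\mathbf U)\|_{\rm ul}\le c_0\kappa^{-2}$ equals $R\mathbf U$.*

*(b) Let $u$ solve (NS) in $D\cap\{z>0\}$, with no condition at $z=0$. If $\limsup_{j\to\infty}\|\nabla(u-R\mathbf U)\|_j<c_0\kappa^{-2}$, then $\|\nabla(u-R\mathbf U)\|_j=O(e^{-c_0j/\kappa^2})$.*

For $y\in\Gamma$ let $Q_h(y)=\{|r-1|<h,\ |\theta-\theta_y|<h,\ |z-z_y|<h\}$. Fix $\Lambda\ge1$. An *$\varepsilon$-rough pipe* is an open set $D\subset\Omega\subset\{r<1+\varepsilon\}$ with the following property.

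**(H)** For each $y\in\Gamma$, every $f\in L^2(\Omega\cap Q_\varepsilon(y))$ of mean zero equals $\operatorname{div}b$ for some $b\in H^1_0(\Omega\cap Q_{\Lambda\varepsilon}(y))^3$ with $\|\nabla b\|\le\Lambda\|f\|$.

The divergence equation is solvable in this sense in every bounded John domain, with a constant depending only on the John constant [ADM]. Hence the pipes of [HLZ] satisfy (H).

**Theorem 3 (Dirichlet wall law and Leray's problem).** *There are $c_1,c_2,C>0$, depending only on $\Lambda$, with the following property. Let $\Phi$ be arbitrary and let $\Omega$ be an $\varepsilon$-rough pipe with $\varepsilon\le c_1\kappa^{-10}$. Then (NS) has exactly one solution with $\|\nabla(u-R\mathbf U)\|_{\rm ul}\le c_2\kappa^{-2}$. It satisfies*
$$\|\nabla(u-R\mathbf U)\|_{\rm ul}\le C\kappa^2|R|\,\varepsilon^{1/2},\qquad \|u-R\mathbf U\|_{\rm ul}\le C(\Lambda,R)\,\varepsilon .$$
*If $\Omega$ coincides with circular pipes $\{r<r_\pm\}$ for large $\pm z$, then $u$ converges exponentially to their Hagen–Poiseuille flows.*

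Now let $\Omega$ be a random $\varepsilon$-rough pipe. Call it *stationary* if its law is invariant under translations along the axis and rotations about it. For open $A$, let $\mathcal F(A)$ be generated by the events $\{K\subset\Omega\}$ with $K\subset A$ compact. We say that $\Omega$ has *finite range* if $\mathcal F(A)$ and $\mathcal F(A')$ are independent whenever $\operatorname{dist}(A,A')\ge\Lambda\varepsilon$.

**Theorem 4 (Navier wall law).** *Let $\Omega$ be stationary with finite range, let $\varepsilon\le c_1\kappa^{-10}$, and let $(u,p)$ be the solution of Theorem 3. There are numbers $\alpha,\gamma$, bounded by $C(\Lambda)$ and depending only on the law of $\Omega$, for which the following holds. Set*
$$u^{\rm N}=R\big[(1-r^2)e_z+\varepsilon\alpha(2r^2-1)e_z+\varepsilon\gamma\, re_\theta\big],\qquad p^{\rm N}=-4R(1-2\varepsilon\alpha)z+\tfrac12(R\varepsilon\gamma r)^2,$$
$$Z_j=\|u-u^{\rm N}\|_{L^2(D_j)}+\|(1-r)\nabla(u-u^{\rm N})\|_{L^2(D_j)}+\sup_{j\le z\le j+1}|\nabla(p-p^{\rm N})(0,z)| .$$
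*Then, with $C=C(\Lambda,R)$,*
$$\sup_j\ \mathbb E\exp\big(Z_j^2/(C\varepsilon^3)\big)\le2 .$$

The pair $(u^{\rm N},p^{\rm N})$ solves the Navier–Stokes equations in $D$ with flux $\Phi$ and the slip condition
$$u^{\rm N}=-\frac{\varepsilon\,\partial_ru_3^{\rm N}}{2(1-2\varepsilon\alpha)}\,(\alpha e_z+\gamma e_\theta)\quad\text{on }\Gamma .$$
The swirl $\gamma$ allows for chiral roughness. It vanishes if the law is also invariant under $\theta\mapsto-\theta$, and then $u^{\rm N}$ is the effective flow of [HLZ]. The last term of $Z_j$ gives their refined Poiseuille law for every flux.

We do not solve Leray's problem for large distortions, and we make no claim about dynamical stability. The powers of $\kappa$ in Theorems 2–4 are not claimed to be optimal.

## 2. Proof of Theorem 1

Let $X=(x',0)$ and $E=X\cdot\nabla=r\partial_r$. Primes on vectors and operators denote horizontal parts, and the subscript $z$ denotes $\partial_z$. We first work in a periodic pipe $B\times(\mathbb R/L\mathbb Z)$ with an axial force. Let $(u,p)$ be a real periodic solution, smooth up to the boundary, of

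$$-\Delta u+R\big(Uu_z-2(X\cdot u)e_z\big)+\nabla p=g\,e_z,\qquad\operatorname{div}u=0,\qquad u|_\Gamma=0.\tag{2.1}$$

Set
$$\phi=X\cdot u,\qquad d=\operatorname{div}'u'=-\partial_zu_3,\qquad\sigma=\phi/U .$$
On $\Gamma$ we have $\phi=d=0$. Since $rd=\partial_r\phi+\partial_\theta u_\theta$, also $\partial_r\phi=0$ on $\Gamma$. Thus $\sigma$ is smooth up to the boundary and vanishes there.

**Proposition 2.1.** *For every $R$,*
$$\begin{aligned}\mathcal J:={}&\int U\big((\Delta'\sigma)^2+2|\nabla'\sigma_z|^2+\sigma_{zz}^2\big)+2\int_\Gamma(\partial_r\sigma)^2+\|\nabla(d+2\sigma)\|^2+\|\nabla u'_z\|^2\\ ={}&-\int g_z\,(E\sigma+d+2\sigma).\end{aligned}$$

Dividing by the base profile is McLeod's device for the two-dimensional Orr–Sommerfeld equation [HM, GGKRS]. The unforced form of (2.2) below appears in [CWZ]. In three dimensions the quotient multiplier leaves an indefinite term of size $R$. The new point is that this term cancels exactly against the energy production of $u_z$, and that the remaining terms form squares.

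*Proof.* **Step 1: eliminating the pressure.** We have $\nabla U=-2X$ and $X\cdot\Delta u=\Delta\phi-2d$. Take the divergence of (2.1), the horizontal divergence of its horizontal part, and its scalar product with $X$. This gives
$$\Delta p=4R\phi_z+g_z,\qquad \Delta'p=\Delta d-RUd_z+2R\phi_z,\qquad -\Delta\phi+2d+RU\phi_z+Ep=0 .$$
Apply $\Delta$ to the third equation. Use the first two, together with $\Delta E=E\Delta+2\Delta'$ and $\Delta(Uf)=U\Delta f-4Ef-4f$. The terms $RE\phi_z$ and $R\phi_z$ cancel, leaving
$$\Delta^2\phi-4\Delta d-RU\partial_z(\Delta\phi-2d)=Eg_z.\tag{2.2}$$

**Step 2: two multipliers.** Multiply (2.2) by $\sigma$ and integrate. Since $U\sigma=\phi$ and $\int\phi\,\Delta\phi_z=-\int\nabla\phi\cdot\nabla\phi_z=0$,
$$\int\sigma\Delta^2\phi+4\int\nabla d\cdot\nabla\sigma+2R\int\phi\,d_z=-\int g_z(E\sigma+2\sigma).\tag{2.3}$$
Next multiply (2.1) by $-u_{zz}$. This field is divergence free, vanishes on $\Gamma$, and has third component $d_z$. The pressure and transport terms integrate to zero, so
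$$\|\nabla u'_z\|^2+\|\nabla d\|^2-2R\int\phi\,d_z=-\int g_z\,d.\tag{2.4}$$

**Step 3: the fourth-order term.** We have $\Delta\phi=U\Delta\sigma-4E\sigma-4\sigma$, which equals $-4\partial_r\sigma$ on $\Gamma$. Green's formula gives
$$\int\sigma\Delta^2\phi=\int U(\Delta\sigma)^2-4\int E\sigma\,\Delta\sigma+4\|\nabla\sigma\|^2+4\int_\Gamma(\partial_r\sigma)^2 .$$
Since $\sigma=0$ on $\Gamma$ and $\operatorname{div}X=2$,
$$\int E\sigma\,\Delta\sigma=\int_\Gamma(\partial_r\sigma)^2-\|\nabla'\sigma\|^2-\frac12\int E|\nabla\sigma|^2=\frac12\int_\Gamma(\partial_r\sigma)^2+\|\sigma_z\|^2 .$$
Since $\Delta U=-4$,
$$2\int U\,\Delta'\sigma\,\sigma_{zz}=2\int U|\nabla'\sigma_z|^2+\int\nabla U\cdot\nabla(\sigma_z^2)=2\int U|\nabla'\sigma_z|^2+4\|\sigma_z\|^2 .$$
The multiples of $\|\sigma_z\|^2$ cancel, and so
$$\int\sigma\Delta^2\phi=\int U\big((\Delta'\sigma)^2+2|\nabla'\sigma_z|^2+\sigma_{zz}^2\big)+2\int_\Gamma(\partial_r\sigma)^2+4\|\nabla\sigma\|^2 .$$
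Insert this in (2.3), add (2.4), and complete the square $\|\nabla(d+2\sigma)\|^2$. ∎

For $f\in C_c^\infty(B)$ one has $\int|\nabla'f|^2-4\int f^2/U=\int U^2|\nabla'(f/U)|^2\ge0$. Hence, for $H^1$ functions vanishing on the wall,
$$2\|f\|\le2\|U^{-1/2}f\|\le\|\nabla'f\|.\tag{2.5}$$

**Corollary 2.2.** *For every $R$, smooth solutions of (2.1) satisfy $\|\nabla u_z\|\le\frac32\|g_z\|$.*

*Proof.* Let
$$a_1=\|U^{1/2}\Delta'\sigma\|,\quad a_2=\|U^{1/2}\sigma_{zz}\|,\quad a_3=\|\nabla(d+2\sigma)\|,\quad a_4=\|\nabla u_z'\|,$$
so that $\sum a_i^2\le\mathcal J$. From $\|\nabla\sigma\|^2=-\int\sigma\Delta\sigma$ and (2.5) we get $2\|\nabla\sigma\|\le a_1+a_2$. Proposition 2.1 and (2.5) now give
$$\mathcal J\le\tfrac12\|g_z\|(a_1+a_2+a_3)\le\tfrac{\sqrt3}{2}\|g_z\|\,\mathcal J^{1/2}.$$
Therefore
$$\|\nabla u_z\|^2=a_4^2+\|\nabla d\|^2\le a_4^2+(a_1+a_2+a_3)^2\le3\mathcal J\le\tfrac94\|g_z\|^2.\qquad∎$$

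### The upper bound

For real $k\ne0$ let
$$\mathcal V_k=\{v\in H^1_0(B;\mathbb C^3):\operatorname{div}'v'+ikv_3=0\},\qquad |v|_k^2=\|\nabla'v\|^2+k^2\|v\|^2 .$$
On the mode $e^{ikz}$, the operator $\mathcal L_R$ acts from $\mathcal V_k$ to its antidual as
$$\mathcal L_{R,k}v=\mathcal O_kv-2R(X\cdot v)e_z,\qquad\mathcal O_k=-\Delta'+k^2+ikRU .$$
Since $\operatorname{Re}\langle\mathcal O_kv,v\rangle=|v|_k^2$, the operator $\mathcal O_k$ has an inverse of norm at most 1. Its compact perturbation $\mathcal L_{R,k}$ is Fredholm of index zero.

Suppose $\mathcal L_{R,k}v=ge_z$ with $g\in C^\infty(\overline B)$. Then $\operatorname{Re}(ve^{ikz})$ is a weak solution of (2.1) with period $2\pi/|k|$ and force $\operatorname{Re}(ge^{ikz})e_z$. It is smooth up to the boundary by Stokes regularity [Ga, Ch. IV]. Corollary 2.2, divided by $|k|$, gives
$$|v|_k\le\tfrac32\|g\|.\tag{2.6}$$
Taking $g=0$ shows that $\mathcal L_{R,k}$ is injective, hence invertible. By density, (2.6) then holds for all $g\in L^2(B)$.

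For a general right side $f$, write $\mathcal L_{R,k}^{-1}f=v_0+v_1$ with $v_0=\mathcal O_k^{-1}f$. Then $\mathcal L_{R,k}v_1=2R(X\cdot v_0)e_z$, which is an axial force. By (2.6) and (2.5), $|v_1|_k\le\frac32|R|\,|v_0|_k$. Thus
$$\|\mathcal L_{R,k}^{-1}\|\le1+\tfrac32|R|\qquad\text{for all }k\neq0 .$$

Now let $v\in\mathcal V(D)$, and let $w\in\mathcal V(D)$ be the Riesz representative of $\mathcal L_Rv$, so that $\mathcal L_Rv=\mathcal L_0w$. Taking the Fourier transform in $z$ gives $\mathcal L_{R,k}\hat v(k)=\mathcal L_{0,k}\hat w(k)$ for almost every $k$. By Plancherel's theorem,
$$\|\nabla v\|\le(1+\tfrac32|R|)\,\|\mathcal L_Rv\|_{\mathcal V'} .$$
This holds for every $R$, and $\mathcal L_0$ is invertible. The method of continuity shows that every $\mathcal L_R$ is invertible.

### The lower bound

We use the classical lift-up effect. Fix a divergence-free $v'\in C_c^\infty(B)^2$ with $x'\cdot v'\not\equiv0$. Let $w\in H^1_0(B)$ solve $-\Delta'w=2x'\cdot v'$. The $z$-independent field $(v',Rw)$ solves the linearized equation with force $(-\Delta'v',0)$.

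We have $\int w=\frac12\int U\,x'\cdot v'=-\frac18\int\nabla'(U^2)\cdot v'=0$. So $w=\operatorname{div}'b$ for some $b\in H_0^1(B)^2$. For a nonzero $\chi\in C_c^\infty(\mathbb R)$, put
$$v_n=\chi(z/n)(v',Rw)-Rn^{-1}\dot\chi(z/n)(b,0)\in\mathcal V(D).$$
Every term containing a derivative of $\chi$ carries a factor $n^{-1}$. Letting $n\to\infty$ with $R$ fixed gives
$$\|\mathcal L_R^{-1}\|^2\ge1+R^2\,\|\nabla'w\|^2/\|\nabla'v'\|^2 .$$
This proves Theorem 1. ∎

## 3. Linear theory in rough pipes

In this section $\Omega$ is an $\varepsilon$-rough pipe, $\varepsilon$ is small in terms of $\Lambda$, and constants depend only on $\Lambda$. The straight pipe $D$ is included, with an absolute $\Lambda$ and arbitrarily small $\varepsilon$.

### Elementary tools

Let $w$ be solenoidal in $\Omega$. Extension by zero gives $\|w\|_j+\|w\|_{L^6(\Omega_j)}\le C\|\nabla w\|_j$. For $S\subset\Gamma$, let $S^\varepsilon$ be the part of $\{1<r<1+\varepsilon\}$ lying radially above $S$. Integration along rays gives
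$$\|w\|_{L^2(S)}\le C\varepsilon^{1/2}\|\nabla w\|_{L^2(S^\varepsilon)},\qquad\|w\|_{L^2(S^\varepsilon)}\le C\varepsilon\|\nabla w\|_{L^2(S^\varepsilon)}.\tag{3.1}$$
Let $m_w(z)=\int_Bw_3\,dx'$. If $w$ has zero flux, then $m_w=-\int_{r>1}w_3\,dx'$, so
$$\|m_w\|_{L^2(j,j+1)}\le C\varepsilon^{3/2}\|\nabla w\|_j.\tag{3.2}$$

Suppose $\psi\in\mathcal V(D)$ solves $-\Delta\psi+\nabla q=f$. Let $\bar q(z)$ be the cross-sectional mean of $q$, and put $\tau=(q-\bar q)e_r-\partial_r\psi$ on $\Gamma$. The local Stokes estimate [Ga, Lemma VI.1.2] and the trace embedding $H^1(D_j)\to L^4(\Gamma_j)$ give
$$\|\psi\|_{H^2(D_j)}+\|\nabla q\|_j+\|\tau\|_{L^4(\Gamma_j)}\le C\sum_{|i-j|\le1}\big(\|f\|_i+\|\nabla\psi\|_i\big).\tag{3.3}$$
For divergence-free $w$ in $D$, with no boundary condition, Green's formula reads
$$\int_Dw\cdot f=\int_D\nabla w:\nabla\psi+\int_\Gamma w\cdot\tau+\int_{\mathbb R}m_w\,\partial_z\bar q.\tag{3.4}$$
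It holds if $w\in H^1(D)$ and $f\in L^2(D)$. It also holds if $w$ is uniformly locally $H^1$ and the right side of (3.3) is summable in $j$.

**Lemma 3.1.** *There is $C_1=C_1(\Lambda)$ with the following property. Let $f\in L^2(\Omega)$ have bounded support and mean zero, and let $N$ be the $C_1\varepsilon$-neighbourhood of its support. Suppose $N\cap D\subset A\subset D$, where $A$ is a bounded John domain. Then $f=\operatorname{div}b$ with $b\in H_0^1(A\cup(\Omega\cap N))^3$ and $\|\nabla b\|\le C\|f\|$. Here $C$ depends only on $\Lambda$ and the John constant of $A$.*

*Proof.* Partition $\{1\le r<1+\varepsilon\}$ into pieces $P_i\subset Q_\varepsilon(y_i)$ such that the boxes $Q_{\Lambda\varepsilon}(y_i)$ have bounded overlap. Choose constants $t_i$ so that $f_i=f1_{P_i}-t_i1_{D\cap Q_\varepsilon(y_i)}$ has mean zero. Then $\|f_i\|\le C\|f\|_{L^2(P_i)}$. Apply (H) to each nonzero $f_i$. The remainder $f-\sum f_i$ has mean zero and vanishes outside $A$, so [ADM] applies to it. Add the resulting fields. ∎

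Let $w$ be solenoidal with zero flux and let $\rho(z)$ be Lipschitz. Then $\operatorname{div}(\rho w)=\rho_zw_3$ has mean zero on each $\Omega_j$. Correct it slab by slab using Lemma 3.1. This produces a solenoidal field $T_\rho w$ with
$$\|T_\rho w-\rho w\|_j+\|\nabla T_\rho w-\rho\nabla w\|_j\le C\sum_{|i-j|\le1}\|\rho_zw\|_i.\tag{3.5}$$
Taking cutoffs for $\rho$ shows that test fields are dense in $\mathcal V(\Omega)$. It also shows that equations with uniformly locally square-integrable terms may be tested with any $\psi\in\mathcal V(\Omega)$ for which $\sum_j\|\nabla\psi\|_j<\infty$.

### Invertibility and localization

**Lemma 3.2.** *If $\varepsilon\le c\kappa^{-3}$, then $\mathcal L_R:\mathcal V(\Omega)\to\mathcal V(\Omega)'$ has an inverse of norm at most $C\kappa$.*

*Proof.* Let $\mathcal L_Rv=f$. Decompose $v=v_0+v_1$ with $v_0\in\mathcal V(D)$ and $v_1\perp\mathcal V(D)$. Apply (3.4) with $v_1|_D$ in the roles of both $w$ and the force. The first term on the right vanishes by orthogonality, and (3.1)–(3.3) give
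$$\|v_1\|_{L^2(D)}\le C\varepsilon^{1/2}\|\nabla v_1\| .$$
The definition of $\mathcal B$ and an integration by parts give
$$|\mathcal B(w,\psi)|\le C\min\big(\|w\|_{L^2(D)}\|\nabla\psi\|,\ \|\nabla w\|\,\|\psi\|_{L^2(D)}\big).$$
Test the equation first with $v_1$. Then test it with $\mathcal V(D)$ and use Theorem 1. We obtain
$$\|\nabla v_1\|\le\|f\|_{\mathcal V'}+C\kappa\varepsilon^{1/2}\|\nabla v\|,\qquad\|\nabla v_0\|\le C\kappa\big(\|f\|_{\mathcal V'}+\kappa\varepsilon^{1/2}\|\nabla v_1\|\big).$$
When $\kappa^3\varepsilon$ is small, these imply $\|\nabla v\|\le C\kappa\|f\|_{\mathcal V'}$. Surjectivity follows by continuity in $R$. ∎

**Lemma 3.3.** *Let $\varepsilon\le c\kappa^{-3}$ and $a=c\kappa^{-2}$, with $c$ small. For each matrix field $F$ with $\|F\|_{\rm ul}<\infty$, there is a unique $v=\mathcal G_RF\in\mathcal V_{\rm ul}(\Omega)$ such that $\langle\mathcal L_Rv,\psi\rangle=\int F:\nabla\psi$ for all test fields. It satisfies*
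$$\|\nabla v\|_j^2\le C\kappa^2\sum_ie^{-2a|i-j|}\|F\|_i^2,\qquad\text{and hence}\qquad\|\nabla v\|_{\rm ul}\le C\kappa^2\|F\|_{\rm ul}.\tag{3.6}$$
*The same holds for the adjoint of $\mathcal L_R$.*

*Proof.* Let $v\in\mathcal V_{\rm ul}(\Omega)$ be a solution and let $\rho=e^{-a|z-j|}$. Then $T_\rho v\in\mathcal V(\Omega)$. Let $\psi$ be a test field. By (3.5), both $\langle\mathcal L_RT_\rho v,\psi\rangle$ and $\langle\mathcal L_Rv,T_\rho\psi\rangle$ differ from
$$\int\rho\,\big(\nabla v-R(\mathbf U\otimes v+v\otimes\mathbf U)\big):\nabla\psi$$
by at most $C\kappa a\|\rho\nabla v\|\|\nabla\psi\|$. The equation gives $|\langle\mathcal L_Rv,T_\rho\psi\rangle|\le C\|\rho F\|\|\nabla\psi\|$. Lemma 3.2 and (3.5) therefore yield
$$\|\rho\nabla v\|\le C\kappa\|\rho F\|+C\kappa^2a\|\rho\nabla v\| .$$
Absorbing the last term proves (3.6), and with it uniqueness.

For existence, solve with $F1_{\{|z|<n\}}$ by Lemma 3.2 and let $n\to\infty$, using (3.6). The proof for the adjoint is identical. ∎

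### Recovering a flow from its trace

In the next lemma, constants also depend on $R$.

**Lemma 3.4.** *There is a linear map $\mathcal K$ from uniformly locally $L^2$ fields on $\Gamma$ to $L^2(D_0)^3$, depending only on $R$, with*
$$\|\mathcal Kg\|\le C\sum_je^{-a|j|}\|g\|_{L^{4/3}(\Gamma_j)}\tag{3.7}$$
*and the following property. Let $w$ be divergence free and uniformly locally $H^1$ in $D$. Suppose that $\langle\mathcal L_Rw,\psi\rangle=\int_DF:\nabla\psi$ for all test fields in $D$, where $\|F\|_{\rm ul}<\infty$. Then*
$$\|w-\mathcal K(w|_\Gamma)\|_{L^2(D_0)}\le C\sum_je^{-a|j|}\big(\|m_w\|_{L^2(j,j+1)}+\|F\|_{L^{6/5}(D_j)}\big).\tag{3.8}$$

*Proof.* For $f\in L^2(D_0)^3$, let $\psi\in\mathcal V(D)$ solve the adjoint problem
$$-\Delta\psi+\nabla q=f+R(\nabla\psi+\nabla\psi^T)\mathbf U .$$
Integrating in $x_1$ writes $f$ as the divergence in $D$ of a matrix field supported in $\overline{D_0}$, of norm at most $C\|f\|$. By (3.6) and (3.3),
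$$\|\nabla\psi\|_{L^6(D_j)}+\|\nabla q\|_j+\|\tau\|_{L^4(\Gamma_j)}\le Ce^{-a|j|}\|f\| .$$
Define $\mathcal K$ by $\int\mathcal Kg\cdot f=\int_\Gamma g\cdot\tau$. Then (3.7) follows from Hölder's inequality. Formula (3.4) becomes
$$\int\big(w-\mathcal K(w|_\Gamma)\big)\cdot f=\int_DF:\nabla\psi+\int_{\mathbb R}m_w\,\partial_z\bar q,$$
which gives (3.8). ∎

## 4. Proofs of Theorems 2 and 3

Let $F_\varepsilon=1_{\{1<r<1+\varepsilon\}}\nabla\big((1-r^2)e_z\big)$, so that $\|F_\varepsilon\|_{\rm ul}\le C\varepsilon^{1/2}$. A test field $\psi$ has zero flux, so $\int\nabla(1-r^2)\cdot\nabla\psi_3=4\int\psi_3=0$. Hence $-\int\nabla\mathbf U:\nabla\psi=\int F_\varepsilon:\nabla\psi$. Also $\int\mathbf U\otimes\mathbf U:\nabla\psi=0$.

Consequently, for $v\in\mathcal V_{\rm ul}(\Omega)$, the field $u=R\mathbf U+v$ solves (NS) if and only if
$$v=\mathcal G_R(RF_\varepsilon+v\otimes v).\tag{4.1}$$
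By (3.6) and the Sobolev inequality, there is $M=C\kappa^2$ such that
$$\|\nabla\mathcal G_RF_\varepsilon\|_{\rm ul}\le M\varepsilon^{1/2},\qquad\|\nabla\mathcal G_R(v\otimes w)\|_{\rm ul}\le M\|\nabla v\|_{\rm ul}\|\nabla w\|_{\rm ul}.\tag{4.2}$$

**Proof of Theorem 2.** (a) In $D$ the term $F_\varepsilon$ is absent. So $\|\nabla v\|_{\rm ul}\le M\|\nabla v\|_{\rm ul}^2$, which forces $v=0$ if $c_0$ is small.

(b) Let $v=u-R\mathbf U$ and take a large integer $J$. Let $\rho$ rise linearly from 0 to 1 on $[J,J+1]$, and be constant on either side. Put $w=T_\rho v$. Then $w\in\mathcal V_{\rm ul}(D)$ and $\|\nabla w\|_{\rm ul}\le Cc_0\kappa^{-2}$. Moreover $w=0$ for $z<J-1$, and $w=v$ for $z>J+2$.

The residual $\langle\mathcal L_Rw,\psi\rangle-\int w\otimes w:\nabla\psi$ vanishes on test fields supported in $\{z>J+2\}$. It is therefore unchanged when $\psi$ is replaced by $\psi-T_{\rho(\cdot-4)}\psi$. By (3.5), it is bounded by a constant times the norm of $\nabla\psi$ on a fixed bounded portion of $D$. Hence
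$$w=\mathcal G_R(F+w\otimes w)$$
for some $F\in L^2$ with bounded support.

Let $\mu_j=e^{a\min(j,n)/2}$ and $W_n=\sup_j\mu_j\|\nabla w\|_j<\infty$. Since $\mu_j\le e^{a|i-j|/2}\mu_i$, estimate (3.6) gives
$$W_n\le C\kappa^2\sup_j\mu_j\|F\|_j+Cc_0W_n .$$
For small $c_0$, this bounds $W_n$ independently of $n$. Let $n\to\infty$. ∎

**Proof of Theorem 3.** If $c_1$ is small, then $M^2|R|\varepsilon^{1/2}\le1/8$. By (4.2), the right side of (4.1) is then a contraction of the ball $\|\nabla v\|_{\rm ul}\le1/(4M)$. Its fixed point satisfies $\|\nabla v\|_{\rm ul}\le2M|R|\varepsilon^{1/2}$.

Suppose that $\Omega$ has an outlet $\{r<r_+\}$. Its Hagen–Poiseuille flow is $u_+=Rr_+^{-4}(r_+^2-r^2)_+e_z$, and $\|\nabla(u_+-R\mathbf U)\|_{\rm ul}\le C|R|\varepsilon^{1/2}$. Thus
$$\|\nabla(u-u_+)\|_{\rm ul}\le C\kappa^3\varepsilon^{1/2}\le Cc_1^{1/2}\kappa^{-2}.$$
For small $c_1$, Theorem 2(b) applies to a translate of $r_+u(r_+x)$, which has flux $\Phi/r_+$. The other outlet is treated by reflection in $z$.

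It remains to prove the $L^2$ bound. From now on constants depend on $\Lambda$ and $R$. In $D$, the field $v$ satisfies the hypothesis of Lemma 3.4 with $F=v\otimes v$, and
$$\|v\otimes v\|_{L^{6/5}(D_j)}\le\|v\|_j^{3/2}\|v\|_{L^6(D_j)}^{1/2}.\tag{4.3}$$
This is $O(\varepsilon)$ by the gradient bound. By (3.1) and (3.2), the trace $v|_\Gamma$ is $O(\varepsilon)$ and $m_v$ is $O(\varepsilon^2)$, uniformly locally in $L^2$. Lemma 3.4 gives $\|v\|_{L^2(D_0)}\le C\varepsilon$. Translating in $z$, and using (3.1) outside $D$, we obtain $\|v\|_{\rm ul}\le C\varepsilon$. ∎

Inserting this last bound in (4.3) and (3.8) also gives
$$\|v-\mathcal K(v|_\Gamma)\|_{L^2(D_0)}\le C\varepsilon^{7/4}.\tag{4.4}$$

## 5. Proof of Theorem 4

We reduce the theorem to the fluctuations of a Stokes flow on $\Gamma$. We then split these into local contributions, one for each dyadic scale. Localizing scale by scale is a familiar strategy in stochastic homogenization [AKM].

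All random fields below are measurable. Indeed, there is a countable subset of $C_c^\infty(\mathbb R^3)$ whose members supported in any given open set $\omega$ span a dense subspace of $H_0^1(\omega)$. So the orthogonal projection onto $H^1_0(\omega)^3$ depends measurably on $\omega$. By alternating projections, so does the projection onto $\mathcal V(\omega)$. Our fields are obtained from these projections by inverting operators and taking limits.

### 5.1. Reduction to the Stokes corrector

Let $s=\mathcal G_0F_\varepsilon$. It does not depend on $\Phi$. Lemmas 3.3 and 3.4 with $R=0$ give, as above,
$$\|\nabla s\|_{\rm ul}\le C(\Lambda)\varepsilon^{1/2},\qquad\|s\|_{\rm ul}+\sup_j\|s\|_{L^2(\Gamma_j)}\le C(\Lambda)\varepsilon.\tag{5.1}$$
Equation (4.1) can be rewritten as
$$v-Rs=\mathcal G_0\big(R(\mathbf U\otimes v+v\otimes\mathbf U)+v\otimes v\big).$$
So $\|\nabla(v-Rs)\|_{\rm ul}\le C\varepsilon$, and by (3.1),
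$$\sup_j\|v-Rs\|_{L^2(\Gamma_j)}\le C\varepsilon^{3/2}.\tag{5.2}$$

Let $g=s|_\Gamma$. By uniqueness of $s$ and stationarity, $\mathbb Eg$ has constant cylindrical components. Its radial component is zero, because $\int_{\Gamma\cap\{0<z<t\}}g\cdot e_r=m_s(0)-m_s(t)$ is bounded uniformly in $t$ and $\Omega$. Define $\alpha$ and $\gamma$ by
$$\mathbb Eg=\varepsilon(\alpha e_z+\gamma e_\theta).$$
They are bounded by (5.1).

The field $\bar s=\varepsilon\alpha(2r^2-1)e_z+\varepsilon\gamma re_\theta$ has trace $\mathbb Eg$ and $m_{\bar s}=0$. It solves the homogeneous linearized equation in $D$: it has no radial component, it is independent of $z$, and $\Delta\bar s$ is a gradient. By Lemma 3.4, $\bar s=\mathcal K\,\mathbb Eg$ on $D_0$.

Since $u-u^{\rm N}=v-R\bar s$, estimates (4.4), (5.2) and (3.7) yield
$$\|u-u^{\rm N}\|_{L^2(D_0)}\le C\varepsilon^{3/2}+|R|\,\|\mathcal K(g-\mathbb Eg)\|.\tag{5.3}$$

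### 5.2. Local problems

Let $y\in\Gamma$ and $\varepsilon\le h\le1/4$, and write $Q_h=Q_h(y)$. Fix once and for all a smooth domain lying between $(0,1)\times(-1,1)^2$ and $(0,2)\times(-2,2)^2$. Let $G$ be the corresponding domain in the coordinates $h^{-1}(1-r,\theta-\theta_y,z-z_y)$. Then $D\cap Q_h\subset G\subset D\cap Q_{2h}$, and the dilates $h^{-1}G$ are uniformly smooth. Put
$$\omega(y,h)=G\cup(\Omega\cap Q_h).$$
This open subset of $\Omega$ is determined by $\Omega\cap Q_h$.

**Lemma 5.1.** *If $w\in\mathcal V(\omega(y,h))$ is orthogonal to $\mathcal V(G)$, then $\|w\|\le C(\varepsilon h)^{1/2}\|\nabla w\|$.*

*Proof.* Solve $-\Delta\psi+\nabla q=w$ in $G$, with $\psi\in\mathcal V(G)$ and $\int_Gq=0$. The $H^2$ Stokes estimate in a smooth bounded domain [Ga, Theorem IV.6.1], the trace theorem and scaling give
$$\|qn-\partial_n\psi\|_{L^2(\partial G)}\le Ch^{1/2}\|w\|_{L^2(G)} .$$
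The trace of $w$ vanishes on $\partial G\setminus\Gamma$. By orthogonality and (3.1),
$$\|w\|^2_{L^2(G)}=\int_{\partial G}w\cdot(qn-\partial_n\psi)\le C(\varepsilon h)^{1/2}\|\nabla w\|\,\|w\|_{L^2(G)} .$$
The part of $w$ outside $D$ is controlled by (3.1). ∎

Set $\mathcal N(w)=\|\nabla w\|_{L^2(Q_h)}+(\varepsilon h)^{-1/2}\|w\|_{L^2(Q_h)}$. The next lemma improves (3.1) for Stokes flows.

**Lemma 5.2.** *Let $w$ be solenoidal in $\Omega$, with $\int\nabla w:\nabla\psi=0$ for all $\psi\in\mathcal V(\Omega\cap Q_h)$. Then*
$$\|w\|_{L^2(\Gamma\cap Q_{h/4})}\le C\varepsilon^{1/2}(\varepsilon/h)^{3/4}\,\mathcal N(w).$$

*Proof.* Let $\delta=\varepsilon/h$. If $\delta$ is bounded below, the claim follows from (3.1). So we may assume that $\delta$ is small.

Let $\tau=1_{\Gamma\cap Q_{h/4}}w$. Let $\beta\in\mathcal V(\omega(y,h))$ solve
$$\int\nabla\beta:\nabla\psi=\int_\Gamma\tau\cdot\psi\qquad\text{for all }\psi\in\mathcal V(\omega(y,h)).$$
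Then $\beta\perp\mathcal V(G)$. By (3.1) and Lemma 5.1, $\mathcal N(\beta)\le C\varepsilon^{1/2}\|\tau\|_{L^2(\Gamma)}$.

For $i=1,2,3$, consider the shell $\Sigma^i=Q_{(i+1)h/4}\setminus\overline{Q_{ih/4}}$. The sets $D\cap\Sigma^i$ are John domains with a uniform constant. Choose cutoffs $0\le\chi_i\le1$ that equal 1 on $Q_{(i+1/3)h/4}$, vanish outside $Q_{(i+2/3)h/4}$, and satisfy $|\nabla\chi_i|\le C/h$.

Let $\zeta$ be either $w$ or $\beta$. By Lemma 3.1, we can correct $\chi_i\zeta$ inside $\Sigma^i$ to a field $T_i\zeta\in\mathcal V(\Omega\cap Q_h)$. The error $\mathcal E_i\zeta=\nabla T_i\zeta-\chi_i\nabla\zeta$ vanishes outside $\Sigma^i$, and
$$\|\mathcal E_i\zeta\|\le Ch^{-1}\|\zeta\|_{L^2(Q_h)}\le C\delta^{1/2}\mathcal N(\zeta).$$

The field $T_3\zeta-T_1\zeta$ vanishes on $Q_{h/4}$. So in both cases $\int\nabla\zeta:\nabla(T_3\zeta-T_1\zeta)=0$. The function $\chi_3-\chi_1$ is nonnegative and equals 1 on $\Sigma^2$. Therefore
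$$\|\nabla\zeta\|^2_{L^2(\Sigma^2)}\le C\delta^{1/2}\mathcal N(\zeta)^2 .$$

Finally, test the equation of $\beta$ with $T_2w$ and that of $w$ with $T_2\beta$, and subtract. The terms $\int\chi_2\nabla\beta:\nabla w$ cancel, so
$$\|\tau\|^2_{L^2(\Gamma)}=\int_{\Sigma^2}\big(\nabla\beta:\mathcal E_2w-\nabla w:\mathcal E_2\beta\big)\le C\delta^{3/4}\mathcal N(w)\,\mathcal N(\beta).$$
The bound on $\mathcal N(\beta)$ completes the proof. ∎

### 5.3. Concentration

For a real random variable $Y$, let $[Y]=\inf\{t>0:\mathbb Ee^{Y^2/t^2}\le2\}$. This is a norm.

We use Hoeffding's inequality in Hilbert space [Pi, Theorem 3.5]. If $Y_n$ are independent and centred, $\|Y_n\|\le b_n$, and $b^2=\sum b_n^2$, then $\mathbb P(\|\sum Y_n\|\ge t)\le2e^{-t^2/(2b^2)}$. In particular $\big[\|\sum Y_n\|\big]\le Cb$.

Let $h_l=2^{-l-2}$ for $0\le l\le L$, where $\varepsilon\le h_L<2\varepsilon$. Partition $\Gamma$ into a family $\mathcal P_0$ of congruent coordinate rectangles with sides between $h_0/8$ and $h_0/4$. Obtain $\mathcal P_l$ by bisecting the sides $l$ times.

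For $S\in\mathcal P_l$ with centre $y_S$, let $s_S\in\mathcal V(\omega(y_S,h_l))$ solve
$$\int\nabla s_S:\nabla\psi=\int F_\varepsilon:\nabla\psi\qquad\text{for all }\psi\in\mathcal V(\omega(y_S,h_l)).$$
This field is $\mathcal F(Q_{h_l}(y_S))$-measurable. The force $F_\varepsilon$ is bounded and vanishes outside the thin layer. So the energy estimate and Lemma 5.1 give
$$\|\nabla s_S\|+(\varepsilon h_l)^{-1/2}\|s_S\|\le C\varepsilon^{1/2}h_l.\tag{5.4}$$

Let $S^+$ be the parent of $S$. Then $Q_{h_l}(y_S)\subset Q_{h_{l-1}}(y_{S^+})$. On $\Gamma$ we have the telescoping sum
$$g=\sum_{S\in\mathcal P_0}1_S(s-s_S)+\sum_{l=1}^L\sum_{S\in\mathcal P_l}1_S(s_{S^+}-s_S)+\sum_{S\in\mathcal P_L}1_Ss_S.\tag{5.5}$$
Each difference in (5.5) satisfies the hypothesis of Lemma 5.2 in $Q_{h_l}(y_S)$.

Fix one of the sums over $\mathcal P_l$ in (5.5), call its terms $g_S$, and write $h=h_l$. Lemma 5.2, (5.1) and (5.4) give the deterministic bound
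$$\|g_S\|_{L^2(S)}\le C\varepsilon h(\varepsilon/h)^{3/4}.$$
For the last sum in (5.5), this bound follows instead from (3.1), (5.4) and $h_L<2\varepsilon$.

Since $|S|\le h^2$, Hölder's inequality and (3.7) give
$$\|\mathcal K(g_S-\mathbb Eg_S)\|\le b_S:=Ce^{-a|z_S|}\,\varepsilon h^{3/2}(\varepsilon/h)^{3/4},$$
where $z_S$ is the axial coordinate of $y_S$. There are $O(h^{-2})$ rectangles per unit length, so
$$\sum_{S\in\mathcal P_l}b_S^2\le C\varepsilon^3(\varepsilon/h)^{1/2}.$$

The first sum in (5.5) contributes at most $\sum b_S\le C\varepsilon^{7/4}$, deterministically. In every other sum, $g_S$ depends only on $\Omega$ within distance $Ch$ of $y_S$. Because $h\ge\varepsilon$, we can split $\mathcal P_l$ into at most $C(\Lambda)$ classes, within each of which these neighbourhoods are $\Lambda\varepsilon$-separated. The variables $g_S$ in one class are independent. Hoeffding's inequality, applied to each class, gives
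$$\Big[\,\Big\|\sum_{S\in\mathcal P_l}\mathcal K(g_S-\mathbb Eg_S)\Big\|\,\Big]\le C\varepsilon^{3/2}(\varepsilon/h_l)^{1/4}.$$
These bounds form a geometric series in $l$. So $\big[\|\mathcal K(g-\mathbb Eg)\|\big]\le C\varepsilon^{3/2}$. By (5.3) and stationarity,
$$\sup_j\big[\|u-u^{\rm N}\|_{L^2(D_j)}\big]\le C\varepsilon^{3/2}.\tag{5.6}$$

### 5.4. Gradient and pressure

In $D$, the differences $w=u-u^{\rm N}$ and $q=p-p^{\rm N}$ satisfy
$$-\Delta w+\nabla q=-\operatorname{div}H,\qquad H=w\otimes u^{\rm N}+u^{\rm N}\otimes w+w\otimes w .$$
Theorem 3 gives $\|w\|_{H^1(D_j)}\le C\varepsilon^{1/2}$. Hence
$$\|H\|_j\le C\|w\|_j+\|w\|_j^{1/2}\|w\|_{L^6(D_j)}^{3/2}\le C\big(\|w\|_j+\varepsilon^{3/2}\big).$$
On concentric interior balls of radii $t$ and $2t$, the Caccioppoli inequality for the Stokes system [GM] reads
$$t\|\nabla w\|_{L^2(B_t)}\le C\big(\|w\|_{L^2(B_{2t})}+t\|H\|_{L^2(B_{2t})}\big).$$
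Squaring and summing over a Whitney cover of $D_j$ gives
$$\|(1-r)\nabla w\|_j\le C\sum_{|i-j|\le1}\|w\|_i+C\varepsilon^{3/2}.\tag{5.7}$$

By interior regularity for steady Navier–Stokes flows [Ga, Ch. IX], $u$ and its derivatives are bounded on $\{r<3/4\}$ by deterministic constants. Thus
$$-\Delta w+u\cdot\nabla w+w\cdot\nabla u^{\rm N}+\nabla q=0$$
is a linear system with uniformly smooth coefficients there. Interior estimates give
$$\sup_{j\le z\le j+1}|\nabla q(0,z)|\le C\sum_{|i-j|\le1}\big(\|w\|_i+\|(1-r)\nabla w\|_i\big).$$
Together with (5.6) and (5.7), this shows $[Z_j]\le C\varepsilon^{3/2}$, which is Theorem 4. ∎

**Remark.** Finite range was used only in §5.3. Apply Lemma 3.4 to the Stokes flow $w=s-\mathbb Es$ in $D$, with $F=-R(\mathbf U\otimes w+w\otimes\mathbf U)$. This gives
$$\|\mathcal K(g-\mathbb Eg)\|\le C\varepsilon^2+C\sum_je^{-a|j|}\|s-\mathbb Es\|_{L^2(D_j)} .$$
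In $D$, the field $-s$ is the normalized boundary layer of [HLZ]. By [HLZ, §3.5], the variables $\varepsilon^{-3/2}\|s-\mathbb Es\|_{L^2(D_j)}$ have uniform exponential moments under their spectral gap inequality, and uniform Gaussian moments under their log-Sobolev inequality. By (5.3) and §5.4, the same holds for $\varepsilon^{-3/2}Z_j$. So the small-flux hypothesis is removed in those two settings as well.
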